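\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lol}{\mathit{ll}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rank}{rank}

\newtheoremstyle{slanted}{}{}{\slshape}{}{\bfseries}{.}{.5em}{}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{ex}[defn]{Example}
\theoremstyle{slanted}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{conj}[defn]{Conjecture}
\newtheorem{question}[defn]{Question}
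\newtheorem{problem}[defn]{Problem}

\title{Short free $(\Z/p)^n$-complexes and Carlsson's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every odd prime $p$, we prove Carlsson's conjecture and its algebraic version for free $(\Z/p)^n$-complexes of dimension at most $c_pn$. Here $c_p\geq 1/60$, and $c_p$ tends to $1$ as $p\to\infty$. The limit $1$ is optimal for the algebraic version. If the dimension is $o(n)$, we show that the homology has total rank at least $p^{n-o(n)}$. For $n\geq 8$ and $p\geq 2^n$, we show that the algebraic counterexamples of Iyengar and Walker are as short as possible.

\paragraph{Mathematics Subject Classification 2020.}
Primary: 55M35, 13D02. Secondary: 20C20, 57S17.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and put $G=(\Z/p)^n$. Carlsson's conjecture \cite{carlsson86} predicts that no non-empty, finite, free $G$-CW complex has less mod-$p$ homology than the $n$-torus. The cellular chains of such a space form a \emph{perfect} complex over $\F_p[G]$, that is, a bounded complex of finitely generated free modules. This leads to the following algebraic version.

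\begin{conj}\label{conjalg}
Every non-acyclic perfect complex $C$ over $\F_p[G]$ satisfies
\[\dim_{\F_p}H_\bullet(C)\geq 2^n.\]
\end{conj}

For $p=2$, both conjectures were recently proved by VandeBogert \cite{vandebogert}. For odd $p$, Iyengar and Walker \cite{iyengarwalker} disproved Conjecture~\ref{conjalg} in every rank $n\geq 8$. Their complexes do not come from spaces \cite{ruepingstephan}, and Carlsson's conjecture is open at every odd prime.

Heller and Stephan \cite{hellerstephan} asked which lower bounds hold for odd $p$, and in which ranks Conjecture~\ref{conjalg} is true. We approach the first question by taking into account the degrees in which the homology lies. The \emph{length} of a non-acyclic complex is the difference between the largest and the smallest degree of its non-zero homology groups. The chain complex of a $d$-dimensional space has length at most $d$, that of the $n$-torus has length $n$, and the Iyengar--Walker complexes have length $n+3$.

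\begin{problem}\label{problem}
For odd $p$, determine the lengths for which Conjecture~\ref{conjalg} holds.
\end{problem}

Adem and Swan \cite{ademswan} settled length one, and Yu \cite{yu} proved Carlsson's conjecture for spaces of dimension two. We are not aware of a result that covers all complexes of some larger length in arbitrarily large rank. Our first main result covers a range of lengths that grows linearly with the rank.

\begin{thm}[Theorems \ref{thm:sixty} and \ref{thm:threshold} for $\F_p$]\label{thm:first}
For each odd prime $p$ there is a constant $c_p\geq 1/60$ such that Conjecture~\ref{conjalg} holds for all $n$ and all complexes of length at most $c_pn$. As $p\to\infty$, one can take
\[c_p=1-O\left(\frac{\log\log p}{\log p}\right).\]
In particular, Carlsson's conjecture holds for finite, free $(\Z/p)^n$-CW complexes of dimension at most $c_pn$.
\end{thm}

The Iyengar--Walker complexes force $c_p\leq 1$. So Theorem~\ref{thm:first} solves Problem~\ref{problem} asymptotically in $p$, uniformly in $n$. No assumption is made on the action of $G$ on homology.

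The reason behind Theorem~\ref{thm:first} is that the homology of a short complex is governed by the order $p^n$ of the group. Our second main result makes this precise.

\begin{thm}[Theorems \ref{thm:growth} and \ref{thm:threshold} for $\F_p$]\label{thm:second}
Let $C$ be a non-acyclic perfect complex over $\F_p[G]$ of length at most $d$.
\begin{enumerate}[i)]
\item If $1\leq d\leq n$, then
\[\dim_{\F_p}H_\bullet(C)\geq p^{\,n-\sqrt{nd}\,(7+\log_2(n/d))}.\]
\item For every $\varepsilon>0$ there are $\gamma>0$ and $p_0$, depending only on $\varepsilon$, such that
\[\dim_{\F_p}H_\bullet(C)\geq |G|^{\gamma}\qquad\text{if $p\geq p_0$ and $d\leq(1-\varepsilon)n$.}\]
\end{enumerate}
\end{thm}

The free $G$-space $(S^1)^d\times(\Z/p)^{n-d}$ has homology of total rank $2^dp^{n-d}$. Thus the exponent in i) is asymptotically correct when $d=o(n)$, and ii) fails for $\varepsilon=0$.

When $p$ is large compared to $n$, we solve Problem~\ref{problem} exactly.

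\begin{thm}[Theorem \ref{thm:sharp} for $\F_p$]\label{thm:third}
If $p$ is odd and $p\geq 2^n$, then Conjecture~\ref{conjalg} holds for all complexes of length at most $n+2$. If moreover $n\geq 8$, the least length of a counterexample is $n+3$.
\end{thm}

These results fall short of Carlsson's conjecture in full. For a fixed odd prime and large $n$, they do not give the bound $2^n$ for spaces of dimension $n$ or more.

The proofs of Theorems~\ref{thm:first} and~\ref{thm:second} have three steps.
\begin{enumerate}
\item A module with a large socle and small Betti numbers in degrees up to $d$ forces every perfect complex of length $d$ to have large homology.
\item Taking tensor powers, one such module for a group of fixed rank gives an exponential bound in all ranks.
\item Suitable modules are obtained from truncations of the group ring, and from pure resolutions whose degrees grow like a high power of the homological degree.
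\end{enumerate}
The intermediate inequalities, Proposition~\ref{prop:tensor} and Theorem~\ref{thm:poincare}, bound the Poincar\'e polynomial of $H_\bullet(C)$ and hold for complexes of any length.

\subsection*{Related work}
For arbitrary perfect complexes, the Loewy lengths of the homology modules add up to at least $n+1$; see \cite{abim}. Heller and Stephan \cite{hellerstephan} bound the total rank in terms of the sizes of certain $p$-nilpotent matrices. In \cite{vandebogert}, VandeBogert announces joint work with Walker giving the lower bound $p^{n/(p-1)}$ for finite free simplicial $G$-sets of any dimension. For odd $p$ the base $p^{1/(p-1)}$ is less than $2$, and it tends to $1$ as $p$ grows.

Adem and Swan \cite{ademswan} showed that a non-invertible endomorphism of a finitely generated free $\F_p[G]$-module has a kernel of dimension at least $p^{n-1}$. Part i) of Theorem~\ref{thm:second} extends this growth rate to all lengths $o(n)$. It is also a statement about homology growth in elementary abelian covers. For first homology, that subject was studied by Lackenby \cite{lackenby} and Yu \cite{yu}.

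Our first step is a version with coefficients of the dimension counts that go back to A.~Heller \cite{heller59}. Taking tensor powers to remove error terms is a standard device. The pure resolutions that we use are those of Eisenbud and Schreyer \cite{eisenbudschreyer}. Zoller \cite{zoller} applied Boij--S\"oderberg theory to the toral rank problem, working over the cohomology ring of the classifying space. Here the pure modules are modules over the group ring itself. Theorem~\ref{thm:third} rests on Walker's theorem \cite{walker} on total Betti numbers. The principle that $(\Z/p)^n$ behaves like a torus for large $p$ was used for products of spheres by Hanke \cite{hanke}.

\subsection*{Outline}
Section~\ref{sec:test} carries out the first two steps. Section~\ref{sec:truncations} treats truncations of the group ring and proves the results that hold at every odd prime. Section~\ref{sec:pure} uses pure resolutions to complete the proofs of Theorems~\ref{thm:first} and~\ref{thm:second}. Section~\ref{sec:large} proves Theorem~\ref{thm:third} and is independent of the preceding arguments.

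\section{Test modules}\label{sec:test}
Let $k$ be a field of characteristic $p>0$. We identify $k[(\Z/p)^n]$ with the local, self-injective algebra
\[\Lambda_n=k[y_1,\ldots,y_n]/(y_1^p,\ldots,y_n^p),\]
and write $J$ for its maximal ideal. All $\Lambda_n$-modules are finitely generated, and $\log$ denotes the natural logarithm.

We always shift a non-acyclic perfect complex $C$ so that its lowest non-zero homology group lies in degree $0$. We set
\[h_j(C)=\dim_kH_j(C),\qquad Q_C(w)=\sum_jh_j(C)w^j,\qquad h(C)=Q_C(1).\]
If $C$ has length at most $d$, then
\begin{equation}\label{eq:length}
h(C)\geq w^{-d}Q_C(w)\qquad\text{for all } w\geq 1.
\end{equation}

\begin{defn}
For a $\Lambda_n$-module $N$, let $s(N)=\dim_k\soc N$ be the dimension of its socle. Let $\beta_j(N)=\dim_k\Ext^j_{\Lambda_n}(N,k)$ be its Betti numbers, and let $P_N(z)=\sum_j\beta_j(N)z^j$ be its Poincar\'e series.
\end{defn}

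Recall that $\beta_j(k)=\binom{n+j-1}{j}$. Induction along a composition series gives
\begin{equation}\label{eq:crude}
\beta_j(N)\leq \binom{n+j-1}{j}\dim_kN\leq n^j\dim_kN.
\end{equation}
By the first inequality, $P_N(z)$ converges for $0\leq z<1$.

\begin{lem}\label{lem:test}
Let $C$ be a non-acyclic perfect complex over $\Lambda_n$ and let $N$ be a $\Lambda_n$-module. Then
\[s(N)\leq\sum_j h_j(C)\,\beta_j(N).\]
\end{lem}
\begin{proof}
Write $\Lambda=\Lambda_n$. We estimate the dimension of $H_0(\Hom_\Lambda(N,C))$ from both sides.

Since $C$ is perfect, $\Hom_\Lambda(N,C)\cong N^*\otimes_\Lambda C$, where $N^*=\Hom_\Lambda(N,\Lambda)\cong\Hom_k(N,k)$. The complex $C$ has no homology in negative degrees, so it is homotopy equivalent to a complex of free modules in non-negative degrees. Therefore
\[H_0(\Hom_\Lambda(N,C))\cong N^*\otimes_\Lambda H_0(C).\]
As $H_0(C)\neq 0$ and $\Lambda$ is local, this module surjects onto $N^*\otimes_\Lambda k$. The latter is dual to $\soc N$. So the dimension in question is at least $s(N)$.

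On the other hand, $C$ is a bounded complex of injective modules. Hence there is a convergent spectral sequence
\[\Ext^i_\Lambda(N,H_j(C))\Longrightarrow H_{j-i}(\Hom_\Lambda(N,C)).\]
The module $H_j(C)$ has a filtration with $h_j(C)$ quotients isomorphic to $k$. Thus the term with $i=j$ has dimension at most $h_j(C)\beta_j(N)$. Summing over $j$ proves the lemma.
\end{proof}

In the next result, the module and the complex may belong to groups of different ranks.

\begin{prop}\label{prop:tensor}
Let $N$ be a non-zero $\Lambda_m$-module and let $w>1$. For every $n$ and every non-acyclic perfect complex $C$ over $\Lambda_n$,
\[Q_C(w)\geq\left(\frac{s(N)}{P_N(1/w)}\right)^{n/m}.\]
\end{prop}
\begin{proof}
Form tensor powers over $k$ and identify both $\Lambda_n^{\otimes m}$ and $\Lambda_m^{\otimes n}$ with $\Lambda_{mn}$. Then $C'=C^{\otimes m}$ is a perfect complex over $\Lambda_{mn}$, and $Q_{C'}=Q_C^m$ by the K\"unneth theorem. Likewise $N'=N^{\otimes n}$ is a $\Lambda_{mn}$-module. Its socle is $(\soc N)^{\otimes n}$. The $n$th tensor power of a minimal free resolution of $N$ is a minimal free resolution of $N'$, so $P_{N'}=P_N^n$. In particular,
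\[\beta_j(N')\leq w^jP_N(1/w)^n\]
for every $j$. Lemma~\ref{lem:test}, applied to $C'$ and $N'$, now yields
\[s(N)^n\leq\sum_jh_j(C')\,w^jP_N(1/w)^n=Q_C(w)^mP_N(1/w)^n.\qedhere\]
\end{proof}

\section{Truncations of the group ring}\label{sec:truncations}
Our first test modules are cyclic and have a socle almost as large as the group. They have many relations, which we compensate for by taking $w$ large.

Grade $\Lambda_m$ by $\deg(y_i)=1$, and let $\eta$ be the largest dimension of a homogeneous component. There are $m(p-1)+1$ non-zero components, so
\begin{equation}\label{eq:eta}
\eta\geq\frac{p^m}{m(p-1)+1}\geq\frac{p^{m-1}}{m}.
\end{equation}

\begin{lem}\label{lem:truncation}
There is a $\Lambda_m$-module $N$ with
\[s(N)\geq\eta,\qquad\beta_0(N)=1,\qquad\beta_1(N)\leq\eta,\qquad\beta_j(N)\leq p^mm^j\quad\text{for all }j.\]
\end{lem}
\begin{proof}
Choose $t$ with $\dim_kJ^t/J^{t+1}=\eta$ and put $N=\Lambda_m/J^{t+1}$. The socle of $N$ contains $J^t/J^{t+1}$. Moreover $\beta_1(N)=\dim_kJ^{t+1}/J^{t+2}\leq\eta$. The last inequality follows from \eqref{eq:crude}.
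\end{proof}

\begin{thm}\label{thm:growth}
Let $C$ be a non-acyclic perfect complex over $\Lambda_n$ of length at most $d$. For every integer $m\geq 1$,
\begin{equation}\label{eq:growth}
h(C)\geq p^{\,n-n/m-md}\,(2m)^{-n/m-d}.
\end{equation}
In particular, if $1\leq d\leq n$, then
\[\log_ph(C)\geq n-\sqrt{nd}\,\bigl(7+\log_2(n/d)\bigr).\]
\end{thm}
\begin{proof}
Let $N$ be as in Lemma~\ref{lem:truncation} and let $w=2mp^m$. Then
\[P_N(1/w)\leq 1+p^m\sum_{j\geq 1}(2p^m)^{-j}\leq 2.\]
Proposition~\ref{prop:tensor}, together with \eqref{eq:length} and \eqref{eq:eta}, gives
\[h(C)\geq(2mp^m)^{-d}\left(\frac{p^{m-1}}{2m}\right)^{n/m},\]
which is \eqref{eq:growth}.

For the second statement take $m=\lceil\sqrt{n/d}\,\rceil\leq 2\sqrt{n/d}$. Then
\[n/m+md\leq 3\sqrt{nd},\qquad n/m+d\leq 2\sqrt{nd},\qquad\log_p(2m)\leq 2+\tfrac12\log_2(n/d).\]
Substituting these in \eqref{eq:growth} finishes the proof.
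\end{proof}

For odd $p$, Theorem~\ref{thm:growth} already gives $h(C)\geq 2^n$ when $d/n$ is below an absolute constant. A better choice of $w$ gives the constant stated in the introduction.

\begin{thm}\label{thm:sixty}
Let $p$ be odd and let $C$ be a non-acyclic perfect complex over $\Lambda_n$ of length at most $n/60$. Then $h(C)\geq 2^n$.
\end{thm}
\begin{proof}
Take $m=10$. The number $\eta$ is at least the coefficient of $t^{10}$ in $(1+t+t^2)^{10}$, which is $8953$. By \eqref{eq:eta}, we also have
\[\frac{p^{10}}{\eta^2}\leq\frac{(10p-9)^2}{p^{10}}\leq\frac{21^2}{3^{10}}<\frac1{100}.\]
Let $N$ be as in Lemma~\ref{lem:truncation} and put $w=5\eta$. Then
\[P_N(1/w)\leq 1+\frac15+p^{10}\sum_{j\geq 2}\left(\frac2\eta\right)^j\leq\frac65+\frac{5p^{10}}{\eta^2}\leq\frac54.\]
Proposition~\ref{prop:tensor} and \eqref{eq:length} yield
\[h(C)\geq(5\eta)^{-n/60}\left(\frac{4\eta}{5}\right)^{n/10}=\left(\frac{4^6\eta^5}{5^7}\right)^{n/60}.\]
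Since $\eta\geq 8000=2^65^3$, the fraction on the right is at least $2^{42}5^8$. This exceeds $2^{60}$ because $5^8>2^{18}$.
\end{proof}

\section{Pure resolutions}\label{sec:pure}
To reach lengths close to $n$, we need $\Lambda_m$-modules whose Betti numbers stay small compared to the socle almost up to degree $m$. We find them among the modules of finite length over $S=k[y_1,\ldots,y_m]$. We write $\beta_i^S$ for Betti numbers over $S$ and use the following two results.

\begin{thm}[{\cite[Theorem 0.1]{eisenbudschreyer}, \cite{herzogkuehl}}]\label{thm:pure}
Let $0=d_0<d_1<\ldots<d_m$ be integers. Over any field $k$, there is a non-zero graded $S$-module $M$ of finite length such that the $i$th term of its minimal free resolution is generated in degree $d_i$. For $1\leq i\leq m$, its Betti numbers satisfy
\[\frac{\beta_i^S(M)}{\beta_0^S(M)}=\prod_{\substack{1\leq l\leq m\\ l\neq i}}\frac{d_l}{|d_l-d_i|}.\]
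\end{thm}

\begin{thm}[Shamash, Eisenbud; see {\cite[\S7]{eisenbud}}]\label{thm:shamash}
For every $\Lambda_m$-module $N$ there is a coefficientwise inequality
\[P_N(z)\leq\frac{\sum_j\beta_j^S(N)z^j}{(1-z^2)^m}.\]
\end{thm}

We choose the degrees $d_i$ so that the Betti numbers decay at a prescribed exponential rate.

\begin{lem}\label{lem:powerlaw}
Let $a\geq 1$ be an integer, and let $M$ be as in Theorem~\ref{thm:pure} for $d_i=i^{a+2}$. Then
\[\sum_{i=0}^m\beta_i^S(M)\,e^{ai}\leq 3m\,(e\sqrt m)^a\,\beta_0^S(M).\]
\end{lem}
\begin{proof}
Fix $1\leq i\leq m$ and consider the factors of the product in Theorem~\ref{thm:pure}. For $l<i$ and $t=l/i$, the factor is
\[\frac{t^{a+2}}{1-t^{a+2}}\leq t^a\frac{t^2}{1-t^2}=\left(\frac li\right)^a\frac{l^2}{i^2-l^2}.\]
For $l>i$ and $t=i/l$, it is
\[\frac1{1-t^{a+2}}\leq\frac1{1-t^2}=\frac{l^2}{l^2-i^2}.\]
Factoring $l^2-i^2=(l-i)(l+i)$ shows that
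\[\prod_{\substack{1\leq l\leq m\\ l\neq i}}\frac{l^2}{|l^2-i^2|}=\frac{2\,(m!)^2}{(m-i)!\,(m+i)!}\leq 2.\]
By Stirling's inequality, $\prod_{l=1}^{i-1}(l/i)=i!/i^i\leq e^{1-i}\sqrt i$. Consequently
\[\beta_i^S(M)\,e^{ai}\leq 2(e\sqrt i)^a\beta_0^S(M).\]
Summing over $1\leq i\leq m$ and adding the term $i=0$ gives the result.
\end{proof}

The Poincar\'e polynomial of the $n$-torus is $(1+w)^n$. At a suitable value of $w$, that of any non-acyclic perfect complex is almost as large.

\begin{thm}\label{thm:poincare}
Let $m\geq 5$ and $a\geq 1$ be integers with $m^{a+2}\leq p$. Every non-acyclic perfect complex $C$ over $\Lambda_n$ satisfies
\[\log Q_C(e^a)\geq an\left(1-\frac{3\log m}{m}\right)-0.15\,n.\]
\end{thm}
\begin{proof}
Let $M$ be as in Lemma~\ref{lem:powerlaw}. It is generated in degree $0$, and its socle lies in degree $d_m-m<p$. Hence every $y_i^p$ annihilates $M$, and $N=\Hom_k(M,k)$ is a $\Lambda_m$-module. By local duality $N\cong\Ext_S^m(M,S)$, so the minimal $S$-free resolution of $N$ is the dual of that of $M$. Thus
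\[s(N)=\beta_0^S(M)\qquad\text{and}\qquad\beta_j^S(N)=\beta_{m-j}^S(M).\]
Put $w=e^a$. Theorem~\ref{thm:shamash} and Lemma~\ref{lem:powerlaw} give
\[P_N(1/w)\leq\frac{\sum_i\beta_i^S(M)w^i}{w^m(1-w^{-2})^m}\leq\frac{3m(e\sqrt m)^a}{w^m(1-w^{-2})^m}\,s(N).\]
By Proposition~\ref{prop:tensor},
\[\frac1n\log Q_C(e^a)\geq a+\log(1-e^{-2a})-\frac{\log(3m)+a\,(1+\frac12\log m)}{m}.\]
We have $\log(1-e^{-2a})\geq\log(1-e^{-2})>-0.15$. The numerator of the last fraction is at most $a(1+\log 3+\frac32\log m)$, and this is at most $3a\log m$ since $m\geq 5$.
\end{proof}

We can now finish the proofs of Theorems~\ref{thm:first} and~\ref{thm:second}.

\begin{thm}\label{thm:threshold}
Let $C$ be a non-acyclic perfect complex over $\Lambda_n$ of length at most $d$.
\begin{enumerate}[i)]
\item Let $m\geq 5$ and $a\geq 1$ be integers with $m^{a+2}\leq p$. If
\[d\leq\left(1-\frac{3\log m}{m}-\frac1a\right)n,\]
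then $h(C)\geq 2^n$. As $p\to\infty$, one can choose $m$ and $a$ so that the coefficient of $n$ is $1-O(\log\log p/\log p)$.
\item For every $\varepsilon>0$ there are $\gamma>0$ and $p_0$, depending only on $\varepsilon$, such that $h(C)\geq p^{\gamma n}$ if $p\geq p_0$ and $d\leq(1-\varepsilon)n$.
\end{enumerate}
\end{thm}
\begin{proof}
For $m$ and $a$ as in i), Theorem~\ref{thm:poincare} and \eqref{eq:length} give
\begin{equation}\label{eq:main}
\log h(C)\geq a\left(n-d-\frac{3\log m}{m}\,n\right)-0.15\,n.
\end{equation}
Under the hypothesis of i), the right-hand side is at least $0.85\,n>n\log 2$. For large $p$, take $m=\lfloor\log p\rfloor$ and $a=\lfloor\log p/\log m\rfloor-2$. Then both $(\log m)/m$ and $1/a$ are $O(\log\log p/\log p)$.

For ii), fix $m\geq 5$ with $3(\log m)/m\leq\varepsilon/4$, and again put $a=\lfloor\log p/\log m\rfloor-2$. If $p$ is large enough in terms of $\varepsilon$, then $a\geq 1$ and \eqref{eq:main} gives
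\[\log h(C)\geq\left(\frac{3\varepsilon a}{4}-0.15\right)n\geq\frac{\varepsilon}{2\log m}\,n\log p.\]
So $\gamma=\varepsilon/(2\log m)$ has the required property.
\end{proof}

\section{From perfect complexes to DG modules at large primes}\label{sec:large}
In this section $p$ is odd. Let $A=k[x_1,\ldots,x_n]$ be graded by $\deg(x_i)=-2$, and let $I=(x_1,\ldots,x_n)$. Differentials have degree $-1$. We call a DG module \emph{finite semifree} if it has a finite filtration whose quotients are finitely generated free modules with zero differential. Such a DG $A$-module $F$ is \emph{minimal} if its differential takes values in $IF$.

Heller and Stephan \cite{hellerstephan} associate a $p$-DG module to every perfect complex. We show that an ordinary DG module is available when the Loewy lengths $\lol\,H_j(C)$ add up to less than $p$. We then apply Walker's theorem to it.

\subsection{Twisted complexes}
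The algebra $E=\Ext^*_{\Lambda_n}(k,k)$ is the tensor product of $A$ with an exterior algebra on classes $u_1,\ldots,u_n$ of cohomological degree $1$. We place $E^i$ in homological degree $-i$. The grading of $\Lambda_n$ gives $E$ a second, internal grading, in which $u_i$ has degree $1$ and $x_i$ has degree $p$.

We use the following standard facts; see \cite[\S3.3 and \S7]{keller}, and \cite{lpwz} for the internal grading.
\begin{enumerate}[a)]
\item The algebra $E$ has a strictly unital $A_\infty$-structure $(m_j)$ modelling the derived endomorphisms of $k$. Here $m_1=0$, the operation $m_2$ is the product, and $m_j$ has cohomological degree $2-j$ and internal degree $0$.
\item A \emph{twisted complex} $(V,\delta)$ consists of a finite-dimensional filtered graded vector space $V$ and an element $\delta\in\End_k(V)\otimes_kE$ of degree $-1$. This element strictly lowers the filtration and satisfies $\sum_j\pm m_j(\delta,\ldots,\delta)=0$, where $m_j$ is extended by composing endomorphisms of $V$. The homotopy category of twisted complexes is equivalent, as a triangulated category, to the triangulated subcategory of the derived category of $\Lambda_n$ generated by $k$. Under this equivalence $(k,0)$ corresponds to $k$.
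\item The cone of a morphism $(V',\delta')\to(V,\delta)$ has underlying space $V\oplus V'[1]$, with $V$ as the lower part of the filtration. The complex of morphisms from $(k,0)$ to $(V,\delta)$ is $V\otimes_kE$, with differential $\sum_j\pm m_{j+1}(\delta,\ldots,\delta,-)$.
\end{enumerate}

For a monomial of $E$, the difference between the internal and the cohomological degree is divisible by $p-2$. So $m_j$ vanishes unless $p-2$ divides $j-2$. In particular,
\begin{equation}\label{eq:gap}
m_j=0\qquad\text{for }2<j<p.
\end{equation}

\begin{prop}\label{prop:tame}
Let $C$ be a perfect complex over $\Lambda_n$ with $\sum_j\lol\,H_j(C)\leq p-1$. Then $H_\bullet(C)\otimes_kA$ has a differential making it a minimal, finite semifree DG $A$-module with finite-dimensional homology.
\end{prop}
\begin{proof}
Put $L=\sum_j\lol\,H_j(C)$. Filter $C$ by its truncations $\tau_{\geq j}C$, and refine this filtration using the submodules $J^iH_j(C)$. This builds $C$ in $L$ steps from shifts of the trivial modules $J^iH_j(C)/J^{i+1}H_j(C)$, with $j$ non-increasing from one step to the next. By b), c) and induction, $C$ corresponds to a twisted complex $(V,\delta)$ whose filtration has these $L$ graded vector spaces as its quotients. In particular, $V\cong H_\bullet(C)$.

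The component of $\delta$ in $\End_k(V)\otimes E^0$ lowers both the degree and the filtration on $V$. Earlier filtration quotients lie in degrees at least as large as later ones, so this component is zero.

Since $L\leq p-1$, a composite of $p-1$ endomorphisms that strictly lower the filtration vanishes. Together with \eqref{eq:gap}, this shows that only $m_2$ contributes to the differential in c). Therefore $P=V\otimes_kE$ is a finite semifree DG module over the graded algebra $E$. Its homology is $\Ext^*_{\Lambda_n}(k,C)$. This is finite-dimensional because $C$ is a bounded complex of finitely generated injective modules.

Let $F=P\otimes_EA$, formed along the quotient map $E\to E/(u_1,\ldots,u_n)=A$. Then $F$ is minimal and finite semifree, with underlying module $V\otimes_kA$. For each $i$, the localization $P[x_i^{-1}]$ is acyclic and semifree over $E[x_i^{-1}]$, hence contractible. So $F[x_i^{-1}]$ is contractible too. Thus every $x_i$ acts nilpotently on the finitely generated $A$-module $H_\bullet(F)$, which is therefore finite-dimensional.
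\end{proof}

\subsection{Complexes of length at most $n+2$}
We need the following case of Walker's theorem.

\begin{thm}[{\cite[Theorem 1]{walker}}]\label{thm:walker}
Over a regular local ring of dimension $n$ and odd characteristic $p$, the Betti numbers of a non-zero module of finite length add up to at least $2^n$.
\end{thm}

\begin{lem}\label{lem:formal}
Let $F$ be a non-zero, minimal, finite semifree DG $A$-module with finite-dimensional homology. If $F$ has a basis in degrees $0,\ldots,n+2$, then $\rank_AF\geq 2^n$.
\end{lem}
\begin{proof}
Write $\partial$ for the differential. By minimality, the basis elements of largest degree are cycles and not boundaries. So $H_\bullet(F)\neq 0$. Let $t$ be the lowest degree in which $F$ has homology.

The long exact sequence shows that the cone of $x_1\colon F[-2]\to F$ has its lowest homology in degree $t-1$. Repeating this for $x_2,\ldots,x_n$ produces the tensor product of $F$ with the Koszul resolution of $k$. That tensor product is quasi-isomorphic to $F\otimes_Ak$, and its lowest homology lies in degree $t-n$. Hence $t\geq n$.

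For $j=n,n+1$, choose a vector space complement $W_j$ of the cycles in $F_j$, and put
\[U=W_{n+1}\oplus\bigl(\partial W_{n+1}\oplus W_n\bigr)\oplus\bigoplus_{j<n}F_j.\]
This is a subcomplex of $F$, and it is acyclic because $t\geq n$. It is an $A$-submodule because the $x_i$ have degree $-2$. The module $F$ vanishes above degree $n+2$, and $\partial F_{n+2}=0$ by minimality. So $H=F/U$ has zero differential, and $F\to H$ is a quasi-isomorphism.

Thus $F$ is a semifree resolution of the non-zero graded $A$-module $H$ of finite length. So is the total complex of a minimal graded free resolution of $H$. Tensoring both with $k$ shows that $\rank_AF$ is the sum of the Betti numbers of $H$. The lemma follows from Theorem~\ref{thm:walker} after localizing at $I$.
\end{proof}

\begin{thm}\label{thm:sharp}
Let $p$ be odd with $p\geq 2^n$, and let $C$ be a non-acyclic perfect complex over $\Lambda_n$ of length at most $n+2$. Then $h(C)\geq 2^n$. For $n\geq 8$, the number $n+2$ cannot be replaced by $n+3$.
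\end{thm}
\begin{proof}
Suppose that $h(C)<2^n$. Then $\sum_j\lol\,H_j(C)\leq h(C)\leq p-1$. Proposition~\ref{prop:tame} provides a DG module of rank $h(C)$ that contradicts Lemma~\ref{lem:formal}.

For $n\geq 8$, the complex of \cite[Theorem 3.1 and Corollary 3.2]{iyengarwalker} has homology of total dimension $2^n-2^{n-6}$. Up to a shift, it is the cone of a map $K[2]\to K$, where $K$ is the Koszul complex on $y_1,\ldots,y_n$ over $\Lambda_n$. So its terms lie in degrees $0,\ldots,n+3$.
\end{proof}

Theorems~\ref{thm:first} and~\ref{thm:third} suggest that the answer to Problem~\ref{problem} may not depend on the odd prime.

\begin{question}
Does Conjecture~\ref{conjalg} hold for all complexes of length at most $n+2$ at every odd prime?
\end{question}

\end{document}
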